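# Top-degree forms control the poles of differential forms and tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kebekus and Schnell showed that forms of top degree decide whether a differential form on a singular space extends to a resolution. We show that they also bound its order of pole, with no loss, on arbitrary singularities. Consequently, any function that clears the poles of all reflexive $k$-forms also clears those of all reflexive forms of lower degree. In particular, the multiplier ideal clears the poles in every degree. The proof does not use Hodge modules. We then pass from forms to tensors: on a normal variety, all covariant tensors extend with logarithmic poles if and only if all pluricanonical forms do. This holds for every log canonical pair.

## 1. Introduction

Let $X$ be a reduced complex space of pure dimension $n$, and let $r\colon Y\to X$ be a resolution. We omit $r^*$ when pulling back functions and forms. Given a $p$-form $\alpha$, the letters $\beta$ and $\gamma$ denote arbitrary local Kähler differentials on $X$ of degrees $n-p$ and $n-p-1$.

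### Known results

Kebekus and Schnell [KS, Theorems 1.1 and 1.2] proved that a holomorphic $p$-form $\alpha$ on $X_{\rm reg}$ extends holomorphically to $Y$ if and only if all the $n$-forms $\alpha\wedge\beta$ and $d\alpha\wedge\gamma$ do. The same holds for extension with logarithmic poles. They deduced that extension of all $k$-forms implies extension of all $p$-forms for $p\le k$ [KS, Theorems 1.4 and 1.5]. This covers rational singularities. Klt and log canonical pairs had been treated in [GKKP].

The strongest later result that I know is due to Park [P, Theorem 1.1]. On a normal variety that is Du Bois in codimension $p+1$, all reflexive $p$-forms extend logarithmically. They extend holomorphically if the variety also has rational singularities in codimension $p$. This contains Flenner's theorem [F] for varieties. Tighe [T] obtained a special case independently.

For general tensors, such as symmetric differentials, Greb, Kebekus and Kovács [GKK, §3] proved logarithmic extension on pairs that are finitely dominated by simple normal crossing (snc) pairs, for example quotient singularities. I know of no such theorem for general klt singularities.

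### New results

Fix a reduced snc divisor $B$ on $Y$. Let $E=\{t=0\}$ be a prime divisor and $\alpha$ a meromorphic form. The *logarithmic order* $a_E(\alpha)$ is the largest integer $a$ such that $t^{-a}\alpha$ is a section of $\Omega^\bullet_Y(\log E)$ at a general point of $E$. For tensors we use $\Omega^1_Y(\log E)^{\otimes m}$ instead.

Let $D=\sum D_EE$ be an effective $\mathbb R$-divisor. A meromorphic form or tensor that is holomorphic off $B$ is *$D$-bounded* if $a_E\ge -D_E$ for every component $E$ of $B$. Thus "$0$-bounded" means "logarithmic".

We call $D$ *anti-nef* if $D\cdot C\le0$ for every curve $C$ contracted by $r$. Examples are the divisor of a holomorphic function on $X$, and any positive multiple of the divisor of an ideal of $\mathcal O_X$ that becomes invertible on $Y$.

A condition holds *in codimension $k$* if it holds over the complement of an analytic subset of $X$ of codimension $>k$. For conditions on poles, this means that it holds along the components $E\subset B$ with $\operatorname{codim}_X r(E)\le k$.

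**Theorem A.** *Let $\alpha$ be a meromorphic $p$-form on $Y$ that is holomorphic off $B$.*

1. *Let $D$ be effective and anti-nef. Then $\alpha$ is $D$-bounded if and only if all $\alpha\wedge\beta$ are $D$-bounded in codimension $p$ and all $d\alpha\wedge\gamma$ are $D$-bounded in codimension $p+1$.*
2. *Let $f\in\mathcal O(X)$. Then $f\alpha$ is holomorphic on $Y$ if and only if all $f\alpha\wedge\beta$ are holomorphic in codimension $p$ and all $f\,d\alpha\wedge\gamma$ are logarithmic in codimension $p+1$.*

The cases $D=0$ and $f=1$ imply [KS, Theorems 1.1 and 1.2]. Indeed, a form satisfying the hypotheses there is meromorphic, because its coefficients in a generic coordinate frame $dz_I$ are quotients of meromorphic $n$-forms. Even in these cases our hypotheses are weaker: only small codimensions are tested, and $d\alpha\wedge\gamma$ may have logarithmic poles in (2). Note also that (2) involves $f\,d\alpha$, not $d(f\alpha)$.

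Now let $X$ be normal, let $r$ be a log resolution, and let $B$ be its exceptional divisor. Define
$$
\mathfrak c_p=\operatorname{Ann}\bigl(\Omega_X^{[p]}/r_*\Omega^p_Y\bigr),\qquad
\mathfrak l_p=\operatorname{Ann}\bigl(\Omega_X^{[p]}/r_*\Omega^p_Y(\log B)\bigr).
$$
If $\Delta\ge0$ is a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier, we write $A_\Delta(E)$ for the log discrepancy and $\mathcal J(X,\Delta)$ for the multiplier ideal.

**Corollary B.** *In this setting, let $D$ be effective and anti-nef.*

1. *If all local reflexive $k$-forms are $D$-bounded, where $k\le n$, then so are all local reflexive $p$-forms for $p\le k$.*
2. *We have $\mathfrak c_n\subseteq\mathfrak c_{n-1}\subseteq\dots\subseteq\mathfrak c_0$ and $\mathfrak l_n\subseteq\mathfrak l_{n-1}\subseteq\dots\subseteq\mathfrak l_0$.*
3. *A function lies in $\mathfrak c_p$ if it lies in $\mathfrak c_n$ in codimension $p$ and in $\mathfrak l_n$ in codimension $p+1$.*
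4. *For every $\Delta$ as above and every $p$, we have $\mathcal J(X,\Delta)\cdot\Omega_X^{[p]}\subseteq r_*\Omega_Y^p$.*

Theorems 1.4 and 1.5 of [KS] give the inclusions in (2) after taking radicals. Their criterion and the Leibniz rule give $\mathfrak c_k^2\subseteq\mathfrak c_p$, which doubles the order of pole. Our bounds are attained (§4). The case $f=1$ of (3) recovers Park's holomorphic extension theorem from its top-degree case.

For the last theorem, let $X$ be a normal complex algebraic variety and $S$ a reduced divisor, possibly zero. Let $r$ be a projective log resolution of $(X,S)$, and let $B$ be the strict transform of $S$ plus the reduced exceptional divisor. An *$m$-tensor on $(X,S)$* is a local section of the reflexive hull of $\Omega^1_X(\log S)^{\otimes m}$.

**Theorem C.**

1. *The following are equivalent:*
   - *(a) $r_*\mathcal O_Y(k(K_Y+B))=\mathcal O_X(k(K_X+S))$ for all $k\ge1$;*
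   - *(b) for all $m\ge1$, every $m$-tensor on $(X,S)$ extends to a section of $\Omega^1_Y(\log B)^{\otimes m}$.*
2. *Let $\Delta\ge S$ be a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. Let $D$ be effective and anti-nef, with $D_E\ge-A_\Delta(E)$ for every exceptional $E\subset Y$. Then every $m$-tensor on $(X,S)$ is $mD$-bounded.*

*In particular, (b) holds if $(X,\Delta)$ is log canonical.*

Symmetric powers and all other Schur functors are direct summands of tensor powers, so they are included.

### Sources of the ideas

Applying Bogomolov–Sommese vanishing on a well-chosen exceptional divisor is Graf's method for the logarithmic Flenner theorem [G2]. We combine it with Cartan's homotopy formula, whose use on twisted logarithmic complexes is classical; compare [SvS] for isolated singularities. The integral estimate in §3 is of Lelong–Jensen type.

Contracting divisors one at a time by the minimal model program is the strategy of [GKKP]. Residues of symmetric differentials on dlt pairs appear in [G1], and slopes on exceptional divisors are related to orders of forms in [XZG]. The positivity behind Theorem C is due to Campana and Păun [CP].

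## 2. Proof of Theorem A(1)

We use two classical facts about a projective manifold $G$ with an snc divisor $B_G$.

- **Deligne** [D, 3.2.14]. Every global section of $\Omega^q_G(\log B_G)$ is closed.
- **Bogomolov–Sommese** [EV, Corollary 6.9]. If $L$ is a big line bundle and $q<\dim G$, then every map $L\to\Omega^q_G(\log B_G)$ is zero.

### Local setup

Theorem A is local on $X$. After shrinking $X$, Hironaka's Chow lemma and resolution give a smooth model dominating $Y$, projective over $X$, on which the preimage of $B$ is snc. Holomorphic and logarithmic forms pull back. Hence the hypotheses pass to this model, with $D$ replaced by its pull-back, and the conclusions descend.

We may therefore assume that $X$ is closed in a ball, that $Y\subset X\times\mathbb P^N$, and that $Y$, $B$ and $D$ have finitely many components. We discard the components of $Y$ on which $\alpha=0$.

The line bundle $\mathcal O_Y(1)$ has a metric whose curvature is a Kähler form $\theta$. The sheaf $r_*(\mathcal O_Y(-1)\otimes\mathcal O_Y(-B))$ is coherent and generically of rank one. By Cartan's Theorem A, $\mathcal O_Y(-1)$ therefore has a section whose divisor $F$ satisfies $F\ge B$. Let $\psi$ be the logarithm of its squared norm. Then:

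- $-F$ is $r$-ample;
- locally $\psi=\log|g|^2+(\text{smooth})$, where $g$ is an equation of $F$;
- $i\partial\bar\partial\psi=\theta$ off $F$.

Let $E$ be a component of $B$, and put $W=r(E)$ and $w=\dim W$. By Sard's theorem and properness, after shrinking $X$ around a general point of $W$ we have:

> (∗) $W$ is smooth and connected, some functions $s_1,\dots,s_w$ on $X$ embed $W$ as an open subset of $\mathbb C^w$, and every stratum of $B$ contained in $E$ is submersive over $W$.

Then $ds_1,\dots,ds_w$ are part of a frame of $\Omega^1_Y(\log B)$ at every point of $E$. We write $ds_J=\bigwedge_{j\in J}ds_j$, $ds=ds_1\wedge\dots\wedge ds_w$, and $B_E=(B-E)|_E$.

### The key step

Put $P=-\sum_{E\subset B}a_E(\alpha)E$. Then $\alpha$ is a section of $\Omega^p_Y(\log B)(P)$ that does not vanish identically on any component of $B$.

**Proposition 2.1.** *Let $E\subset B$ be a component with $a:=a_E(\alpha)\ne0$, and put $c=\operatorname{codim}r(E)$. Suppose that $-P$ is big on every component of a general fibre of $E\to r(E)$. Then, near a general point of $r(E)$, one of the following holds:*

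- *$c\le p$, and $a_E(\alpha\wedge\beta)=a$ for some $\beta$;*
- *$c\le p+1$, and $a_E(d\alpha\wedge\gamma)=a$ for some $\gamma$.*

*Proof.* Arrange (∗), and replace $E$ by a connected component. The bundle
$$
\mathcal V=\Omega^1_Y(\log B)|_E\,/\,\langle ds_1,\dots,ds_w\rangle
$$
has rank $c$. For each $q$ the residue gives an exact sequence
$$
0\to\Omega^q_{E/W}(\log B_E)\to\textstyle\bigwedge^q\mathcal V\xrightarrow{\ \rm res\ }\Omega^{q-1}_{E/W}(\log B_E)\to0. \tag{2.1}
$$

Choose a maximal subset $J\subseteq\{1,\dots,w\}$ with $a_E(\alpha\wedge ds_J)=a$, and put $\alpha'=\alpha\wedge ds_J$. The restriction of $\alpha'$ to $E$, as a section of $\Omega^\bullet_Y(\log B)(P)|_E$, is nonzero. By maximality, its wedge product with every $ds_j$ vanishes. It therefore equals $\eta\wedge ds$ for a unique nonzero section $\eta$ of $(\bigwedge^q\mathcal V)(P)$, where
$$
q=p+|J|-w\le\min(p,c).
$$
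If $q=c$, then $\alpha'$ has degree $n$, and the first alternative holds with $\beta=ds_J$.

Suppose that $q\le c-1$. A component $G$ of a general fibre is a projective manifold of dimension $c-1$. On $G$, the section $\operatorname{res}\eta$ is a map $\mathcal O_G(-P)\to\Omega^{q-1}_G(\log B_E|_G)$, and this map is zero by Bogomolov–Sommese. Hence $\operatorname{res}\eta=0$.

By (2.1), $\eta$ is then a nonzero section of $\Omega^q_{E/W}(\log B_E)(P)$. Bogomolov–Sommese now gives $q=c-1$. So $c\le p+1$, and $\alpha'$ has degree $n-1$.

Take coordinates at a general point of $E=\{t=0\}$. Put $\xi=t\,\partial/\partial t$ and $\mathcal K=t^{a+1}\Omega^\bullet_Y(\log E)$. The sheaf $\mathcal K$ is stable under $d$ and under contraction $\iota_\xi$. The equation $\operatorname{res}\eta=0$ says that $\iota_\xi\alpha'\in\mathcal K$. The Lie derivative $L_\xi$ acts on $t^a\Omega_Y^\bullet(\log E)/\mathcal K$ as multiplication by $a$. Cartan's formula gives
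$$
\iota_\xi d\alpha'=L_\xi\alpha'-d\iota_\xi\alpha'\equiv a\,\alpha'\not\equiv0\pmod{\mathcal K}.
$$
Thus $d\alpha'=d\alpha\wedge ds_J$ has logarithmic order exactly $a$. This is the second alternative. ∎

*Proof of Theorem A(1).* Neither $d$ nor wedge product with a holomorphic form decreases $a_E$. This proves necessity.

Conversely, suppose that $\alpha$ is not $D$-bounded. Then
$$
\lambda=\max_{E\subset B}\frac{P_E-D_E}{F_E}
$$
is positive. Let $E$ attain the maximum, and write
$$
-P=-(D+\lambda F)+(D+\lambda F-P).
$$
The first summand is ample on the fibres of $r$. The second is effective and does not contain $E$. Hence $-P$ is big on every component of a general fibre of $E\to r(E)$.

Moreover, $a_E(\alpha)=-D_E-\lambda F_E<-D_E\le0$. Proposition 2.1 therefore produces a test form that violates the hypothesis along $E$. ∎

## 3. Proof of Theorem A(2)

We keep the local setup of §2.

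**Proposition 3.1.** *Let $\alpha$ be a logarithmic $p$-form. If all $\alpha\wedge\beta$ are holomorphic in codimension $p$, then $\alpha$ is holomorphic.*

*Proof.* Suppose not, and replace $B$ by the polar divisor of $\alpha$. Among the images of its components, choose one, $W$, of maximal dimension $w$. Shrink $X$ around a general point $x\in W$. Then every component of $B$ maps onto $W$ and satisfies (∗), with the same functions $s_j$.

Choose $J$ maximal such that $\alpha'=\alpha\wedge ds_J$ is not holomorphic, and let $k=p+|J|$. If $k=n$, then $\operatorname{codim}W=n-w\le p$, contrary to the hypothesis. So $k<n$. By maximality, every $\alpha'\wedge ds_j$ is holomorphic.

*Step 1: $d\alpha'$ is holomorphic.* For each component $E$ of $B$, the residue $\operatorname{Res}_E\alpha'$ has zero wedge product with every $ds_j$. It therefore equals $\eta\wedge ds$ for a relative logarithmic form $\eta$ on $E/W$. By Deligne's theorem, $\eta$ is closed on every fibre. Hence
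$$
\operatorname{Res}_E(d\alpha')=-d(\eta\wedge ds)=0.
$$
A logarithmic form with zero residue along every component is holomorphic.

*Step 2: a cut-off function.* Choose $\chi_1\ge0$ in $C_c^\infty(s(W))$, equal to $1$ near $s(x)$. Choose $\chi_2\ge0$ in $C^\infty_c(X)$, equal to $1$ near the compact set $W\cap s^{-1}(\operatorname{supp}\chi_1)$. Put $\chi=\chi_1(s)\chi_2$.

Near $W$ we have $\chi=\chi_1(s)$, so there $\partial\chi$ is a smooth combination of the $ds_j$. It follows that
$$
\partial(\chi\alpha')=\partial\chi\wedge\alpha'+\chi\,d\alpha'
$$
extends to a smooth form with compact support on $Y$.

*Step 3: $\alpha'$ is square-integrable near $r^{-1}(x)$.* Put
$$
T=i^{k^2}\alpha'\wedge\overline{\alpha'}\wedge\theta^{n-k-1}.
$$
Let $\kappa$ be a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\kappa_R=\kappa(\psi+R)$. The form $\kappa_R\,\chi\,i\bar\partial\psi\wedge T$ has type $(n-1,n)$ and compact support in $Y\setminus F$. Stokes' theorem gives
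$$
\int\kappa_R\,\chi\,\theta\wedge T+\int\kappa'(\psi+R)\,\chi\,i\partial\psi\wedge\bar\partial\psi\wedge T=\int\kappa_R\,i\bar\partial\psi\wedge\partial(\chi T).
$$
Both integrands on the left are nonnegative. Since $\partial\overline{\alpha'}=0$ off $F$, letting $R\to\infty$ gives
$$
\int\chi\,\theta\wedge T\le\int\Bigl|\,\partial(\chi\alpha')\wedge\overline{\partial\psi\wedge\alpha'}\wedge\theta^{n-k-1}\Bigr|.
$$

The right side is finite. To see this, compute it on a log resolution of $F$. There $\partial\psi\wedge\alpha'$ is a combination of logarithmic forms with smooth coefficients, and the other factors are smooth. So the integrand has compact support and is locally $O(1/|t_1\cdots t_l|)$ in coordinates, which is integrable.

Thus $\alpha'$ is square-integrable near $r^{-1}(x)$, and hence holomorphic there. This is a contradiction, because every component of $B$ meets $r^{-1}(x)$. ∎

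*Proof of Theorem A(2).* Discard the components on which $f=0$, and put $D=\operatorname{div}_Y f$. A form $\omega$ that is holomorphic off $B$ is $D$-bounded exactly when $f\omega$ is logarithmic. Necessity therefore follows from part (1). Conversely, under the stated conditions part (1) shows that $f\alpha$ is logarithmic, and Proposition 3.1 applies to $f\alpha$. ∎

## 4. Corollary B and sharpness

*Proof of Corollary B.* Let $\alpha$ be a reflexive $(k-1)$-form with $k\le n$. Each $\beta$ has positive degree, so it is locally a sum of terms $dz_j\wedge\beta_j$. Every test form of $\alpha$ is thus a sum of products of a Kähler differential with one of the reflexive $k$-forms $\alpha\wedge dz_j$ and $d\alpha$. Theorem A and descending induction give (1) and (2). For the ideals $\mathfrak l_p$, use $D=\operatorname{div}f$.

All test forms are reflexive $n$-forms, so (3) follows from Theorem A(2).

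For (4), let $\omega\ne0$ be a local reflexive $n$-form. The divisor $\operatorname{div}_X\omega+\Delta$ is effective and $\mathbb Q$-Cartier, and
$$
a_E(\omega)=A_\Delta(E)+\operatorname{ord}_E r^*(\operatorname{div}_X\omega+\Delta)\ge A_\Delta(E).
$$
A function $f\in\mathcal J(X,\Delta)$ satisfies $\operatorname{ord}_Ef+A_\Delta(E)>0$ for all $E$. Hence $a_E(f\omega)\ge1$, so $f\omega$ is holomorphic. Thus $\mathcal J(X,\Delta)\subseteq\mathfrak c_n\subseteq\mathfrak c_p$. ∎

**The bounds are attained.** Let $C\subset\mathbb C^{c+1}$, with $c\ge2$, be the cone over a smooth hypersurface of degree $e\ge c+2$. Blow up the vertex, with exceptional divisor $E$. Let $\omega$ be the standard generator of $\omega_C$ and $\xi$ the Euler field. Then
$$
a_E(\omega)=a_E(\iota_\xi\omega)=c+1-e<0.
$$
It follows that $\mathfrak l_c=\mathfrak l_{c-1}=\mathfrak m^{e-c-1}$. For $c=2$, the tensors $(\iota_\xi\omega)^{\otimes m}$ attain the bound in Theorem C(2).

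**The codimensions are optimal.** On $C\times\mathbb C^w$, the closed form $\omega$ shows that "codimension $p$" cannot be lowered in Theorem A. The form $\iota_\xi\omega$ shows the same for "codimension $p+1$".

**Anti-nefness is needed.** Blow up the origin of $\mathbb C^2$, and let $D$ be the strict transform of $\{x=0\}$. All test forms of $\alpha=1/x$ are $D$-bounded, but $\alpha$ is not.

**Rational singularities do not suffice for tensors.** Let $G$ be a smooth surface of general type with $p_g=q=0$, and let $L$ be sufficiently ample. The cone over $(G,L)$ is rational. Nonzero sections of $kK_G-L$ give pluricanonical forms of logarithmic order $-1$ along the exceptional divisor. So one cannot restrict to $k=1$ in Theorem C(1a).

## 5. A slope inequality for tensors

From now on all spaces are algebraic. We use standard facts on pairs, adjunction and the minimal model program from [KM].

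Let $G$ be a normal variety of dimension $d$, and let $\Theta=\sum b_ZZ$ have rational coefficients in $[0,1]$. For a nonzero rational $j$-tensor $\sigma$ we define a $\mathbb Q$-divisor $\operatorname{div}_\Theta\sigma$ as follows. At a general point of a prime divisor $Z=\{u=0\}$, expand $\sigma$ in the frame
$$
u^{-b_Z}du,\ dz_2,\ \dots,\ dz_d. \tag{5.1}
$$
The coefficient of $Z$ is the least order in $u$ of the coefficients in this expansion. It is independent of the coordinates, and it is nondecreasing in $b_Z$. For reduced $\Theta$, this is the divisor of $\sigma$ as a section of $\Omega^1_G(\log\Theta)^{\otimes j}$.

**Lemma 5.1.** *Let $(G,\Theta)$ be a projective log canonical pair of dimension $d\ge1$ with $K_G+\Theta$ nef. For every nonzero rational $j$-tensor $\sigma$ and every ample $\mathbb Q$-divisor $Q$,*
$$
\operatorname{div}_\Theta\sigma\cdot Q^{d-1}\le j\,(K_G+\Theta)\cdot Q^{d-1}.
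$$

*Proof.* The case $j=0$ is clear. Let $\mu\colon G'\to G$ be a log resolution, and let $\Theta'$ be the strict transform of $\Theta$ plus the reduced exceptional divisor. Then $K_{G'}+\Theta'$ is pseudo-effective.

On an adapted Kawamata cover $\pi\colon\widehat G\to G'$, the frames (5.1) define the orbifold cotangent bundle $\mathcal E$. It has $c_1(\mathcal E)=\pi^*(K_{G'}+\Theta')$. We measure degrees against the movable class $(\pi^*\mu^*Q)^{d-1}$.

Since $K_{G'}+\Theta'$ is pseudo-effective, every quotient of $\mathcal E$ has nonnegative degree [CP, Theorem 1.3]. Hence $\mu_{\max}(\mathcal E)\le\deg\mathcal E$. Maximal slopes with respect to movable classes are additive under tensor products [CP, §2.3], so $\mu_{\max}(\mathcal E^{\otimes j})\le j\deg\mathcal E$.

The tensor $\sigma$ gives an inclusion $\mathcal O(\pi^*\operatorname{div}_{\Theta'}\sigma)\subset\mathcal E^{\otimes j}$. The claim follows from the projection formula. ∎

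**Lemma 5.2.** *Let $(V,B)$ be a projective $\mathbb Q$-factorial dlt pair with $B$ reduced. Let $\Gamma\ge0$ be a $\mathbb Q$-divisor with $(V,B+\Gamma)$ log canonical, and let $\tau\neq0$ be a rational $m$-tensor on $V$. Let $E$ be a component of $B$, let $E\to W$ be a surjective morphism, and let $G$ be a component of a general fibre. Assume that $d=\dim G\ge1$ and that $(K_V+B+\Gamma)|_G$ is nef. Then, for every ample $\mathbb Q$-divisor $Q$ on $G$,*
$$
(\operatorname{div}_B\tau)|_G\cdot Q^{d-1}\le m\,(K_V+B+\Gamma)|_G\cdot Q^{d-1}.
$$

*Proof.* The divisor $E$ is normal. By adjunction, write $(K_V+B)|_E=K_E+\Theta_0$, and put $\Theta=\Theta_0+\Gamma|_E$. The pairs $(E,\Theta)$ and $(G,\Theta|_G)$ are log canonical, and $K_G+\Theta|_G=(K_V+B+\Gamma)|_G$.

After multiplying $\tau$ by a rational function, we may assume that $M=\operatorname{div}_B\tau$ does not contain $E$.

*The leading term of $\tau$.* Let $s_1,\dots,s_w$ be a transcendence basis of $\mathbb C(W)$. The fibre $U$ of $\Omega^1_V(\log B)$ at the generic point of $E$ has the flag
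$$
0\subset\langle ds_1\rangle\subset\dots\subset\langle ds_1,\dots,ds_w\rangle\subset\Omega^1_{\mathbb C(E)/\mathbb C}\subset U. \tag{5.2}
$$
One successive quotient is $\Omega^1_{\mathbb C(E)/\mathbb C(W)}$. The others are lines, trivialised by the $ds_i$ and by the residue.

Give $U^{\otimes m}$ the lexicographic filtration induced by (5.2). The element $\tau|_E$ is nonzero. Its leading term is therefore a nonzero element
$$
\sigma\in(\Omega^1_{\mathbb C(E)/\mathbb C(W)})^{\otimes j}\qquad\text{for some }0\le j\le m.
$$
We claim that
$$
\operatorname{div}_{\Theta_0|_G}(\sigma|_G)\ge M|_G. \tag{5.3}
$$
Since $G$ is general, it suffices to check the corresponding inequality for the relative tensor $\sigma$ at a general point of each prime divisor $Z\subset E$ that dominates $W$. Let $b$ be the coefficient of $Z$ in $\Theta_0$.

*A local cover.* If $Z$ lies on another component of $B$, then $(V,B)$ is snc at the generic point of $Z$, and $b=1$. In this case let $\nu\colon\widetilde V\to V$ be the identity.

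Otherwise $(V,B)$ is plt near the generic point of $Z$. Let $\nu$ be the local index-one cover of the divisor $E$. It is étale in codimension one. The divisor $\widetilde E=\nu^*E$ is Cartier, and it is normal because $(\widetilde V,\widetilde E)$ is plt [KM, 5.20 and 5.51]. Hence $\widetilde E$, and therefore $\widetilde V$, is smooth at the generic point of a divisor $\widetilde Z\subset\widetilde E$ over $Z$. Adjunction gives $K_{\widetilde E}=\nu^*(K_E+\Theta_0)$ there. So $b=1-1/k$, where $k$ is the ramification index of $\widetilde E\to E$ along $\widetilde Z$.

In both cases, put $\widetilde B=\nu^*B$. Since $\widetilde Z$ dominates $W$, the flag (5.2) extends at a general point of $\widetilde Z$ to a flag of subbundles of $\Omega^1_{\widetilde V}(\log\widetilde B)|_{\widetilde E}$. The trivialisations of the line quotients extend as well. The remaining quotient has the relative frame (5.1), with $b_Z=b$.

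Because $\nu$ is étale in codimension one, we can write locally $\nu^*\tau=g\tau_0$, where $\operatorname{div}g=\nu^*M$ and $\tau_0$ is a regular logarithmic tensor. The leading term of $\tau_0|_{\widetilde E}$ is $\nu^*\sigma/g$, so this is regular in the frame (5.1). This proves (5.3).

Finally, $\Theta\ge\Theta_0$ gives $\operatorname{div}_{\Theta|_G}(\sigma|_G)\ge M|_G$. Apply Lemma 5.1, and use $j\le m$ and the nefness of $K_G+\Theta|_G$. ∎

## 6. Proof of Theorem C

Pluricanonical forms are a direct summand of a tensor power, so (1b) implies (1a). We prove the converse and part (2) together. For the converse, put $D=0$.

We may assume that $X$ is affine. Suppose that $\tau$ is an $m$-tensor on $(X,S)$ that is not $mD$-bounded.

Let $\overline X$ be the normalisation of a projective closure of $X$. Let $H_0$ be the pull-back of the hyperplane at infinity, on $\overline X$ or on any model over it. Extend $r$ to $\overline Y\to\overline X$, with $\overline Y$ smooth and projective and the closure $\overline B$ snc. Choose a general ample $\mathbb Q$-divisor $H$ with small coefficients such that $K_{\overline Y}+\overline B+H$ is ample.

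Since $X$ is affine and $r$ is birational, there is an effective $\mathbb Q$-divisor $F\sim_{\mathbb Q}-H|_Y$ on $Y$ whose support contains $B$. The negative coefficients of $\operatorname{div}_B\tau$ on $Y$ are all exceptional. Let $\lambda>0$ be minimal such that
$$
N:=\operatorname{div}_B\tau+mD+\lambda F\ge0\quad\text{on }Y.
$$
Fix an exceptional divisor $E$ with $N_E=0$.

The divisors $D$, $F$ and $N$ are defined only over $X$. We will intersect them only with subvarieties lying over points of $X$. Subscripts on divisors will denote push-forwards to other models.

### Step 1: the minimal model program

Fix a rational number $0<\varepsilon<1$. The divisor $\overline B+\varepsilon H$ is $\mathbb Q$-linearly equivalent to a big klt boundary. By [BCHM, Corollary 1.4.2], the $(K_{\overline Y}+\overline B+\varepsilon H)$-MMP over $\overline X$ with scaling of $(1-\varepsilon)H$ terminates:
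$$
\overline Y=V_1\dashrightarrow V_2\dashrightarrow\dots\dashrightarrow V.
$$
The divisor $K_V+B_V+\varepsilon H_V$ is log canonical and nef over $\overline X$.

The ray $R_i$ of the $i$-th step satisfies
$$
(K_{V_i}+B_i+\varepsilon_iH_i)\cdot R_i=0,\qquad H_i\cdot R_i>0,
$$
where the rational numbers $\varepsilon_i\in(\varepsilon,1]$ are nonincreasing. Each step is thus $(K+B)$-negative. So $(V_i,B_i)$ and $(V,B_V)$ are $\mathbb Q$-factorial dlt pairs. The pairs $(V_i,B_i+\varepsilon_iH_i)$ are log canonical.

Suppose that $E$ has not been contracted on $V_i$. Let $G$ be a positive-dimensional component of a general fibre of a morphism from $E_i$ over $\overline X$. Let $Q$ be ample on $G$. Take a common resolution with maps $g$ to $\overline Y$ and $g'$ to $V_i$, and let $G'$ be the strict transform of $G$.

If $\Lambda$ is an $r$-nef divisor on $Y$, the negativity lemma shows that $g'^*\Lambda_i-g^*\Lambda$ is effective and $g'$-exceptional over $X$. It therefore does not contain $G'$. Hence
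$$
\Lambda_i|_G\cdot Q^{\dim G-1}\ge g^*\Lambda|_{G'}\cdot(g'^*Q)^{\dim G-1}\ge0. \tag{6.1}
$$

### Step 2: $E$ is never contracted

Suppose that the $i$-th step contracts $E_i$. Let $G$ be a component of a general fibre of this contraction on $E_i$, and let $Q$ be ample on $G$. The curve class $\zeta=Q^{\dim G-1}$ spans $R_i$.

The divisor $N_i$ is effective and does not contain $E_i$, so $N_i\cdot\zeta\ge0$. On the other hand:

- $\operatorname{div}_{B_i}\tau\cdot\zeta\le0$, by Lemma 5.2 with $\Gamma=\varepsilon_iH_i$;
- $D_i\cdot\zeta\le0$, by (6.1) with $\Lambda=-D$;
- $F_i\cdot\zeta=-H_i\cdot\zeta<0$.

Together these give $N_i\cdot\zeta<0$, a contradiction. So $E$ survives on $V$, for every $\varepsilon$.

### Step 3: proof of (2)

Choose $\varepsilon<\lambda/m$. Let $\rho\colon V\to\overline X$ be the structure map, and work over $X$. Write
$$
K_V+B_V=\rho^*(K_X+\Delta)+A.
$$
The exceptional coefficients of $A$ are the log discrepancies, and $\rho_*A=S-\Delta\le0$. Put
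$$
N'=\operatorname{div}_{B_V}\tau-mA+m\varepsilon F_V\ \equiv_X\ \operatorname{div}_{B_V}\tau-m(K_V+B_V+\varepsilon H_V).
$$
The non-exceptional coefficients of $N'$ are nonnegative. Its coefficient along $E_V$ is at most
$$
a_E(\tau)+mD_E+m\varepsilon F_E=(m\varepsilon-\lambda)F_E<0.
$$

Choose an effective divisor $F'$ on $\rho^{-1}(X)$ that contains all exceptional divisors and has $-F'$ relatively ample. Let $\lambda'>0$ be minimal with $N'+\lambda'F'\ge0$. Some exceptional divisor $E'$ has coefficient zero in this sum.

Let $G$ be a component of a general fibre of $E'\to\rho(E')$, and let $\zeta=Q^{\dim G-1}$ with $Q$ ample on $G$. Lemma 5.2 with $\Gamma=\varepsilon H_V$ gives $N'\cdot\zeta\le0$. Therefore
$$
0\le(N'+\lambda'F')\cdot\zeta<0.
$$
This contradiction proves (2). For a log canonical pair we may take $D=0$.

### Step 4: proof that (1a) implies (1b)

Now $D=0$. We construct a pluricanonical form with a worse than logarithmic pole along $E$.

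Fix an integer $\ell\ge2n+1$ such that $L=K_{\overline Y}+\overline B+\ell H_0$ is big. Let $L_\varepsilon$ be the push-forward of $L+\varepsilon H$ to $V$.

By the cone theorem, each $(K_V+B_V+\varepsilon H_V)$-negative extremal ray contains a curve on which this divisor has degree at least $-2n$. Such a curve is not contracted to a point of $\overline X$, so its $H_0$-degree is at least $1$. Hence $L_\varepsilon-H_0$ is nef.

Let $d=n-1-\dim r(E)\ge1$. Let $h>0$ be the $H$-degree of a component of a general fibre of $E\to r(E)$. It does not depend on $\varepsilon$. Let $G$ be a component of a general fibre of $E_V\to\rho(E_V)$, and let $Q$ be ample on $G$. Then
$$
m\,L_\varepsilon\cdot Q^{d-1}\ \ge\ \operatorname{div}_{B_V}\tau\cdot Q^{d-1}\ \ge\ \lambda H_V\cdot Q^{d-1}\ \ge\ \lambda\,h^{1/d}(Q^d)^{1-1/d}.
$$
The first inequality is Lemma 5.2. The second holds because $N_V$ is effective and does not contain $E_V$. The third follows from (6.1) with $\Lambda=H$ and the Khovanskii–Teissier inequality on $G'$.

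Take $Q=L_\varepsilon|_G+\delta Q_0$, with $Q_0$ ample and $\delta>0$ rational. Since $L_\varepsilon\cdot Q^{d-1}\le Q^d$, we obtain $Q^d\ge(\lambda/m)^dh$. Letting $\delta\to0$ and using that $L_\varepsilon-H_0$ is nef, we get
$$
L_\varepsilon^{n-1}\cdot E_V\ \ge\ L_\varepsilon^d\cdot H_0^{\,n-1-d}\cdot E_V\ \ge\ L_\varepsilon^d\cdot G\ \ge\ (\lambda/m)^dh. \tag{6.2}
$$

By [BFJ, Theorem A], the volume function of a projective variety is $C^1$ on the big cone. At a nef and big class $M$, its derivative in a direction $M'$ is $nM^{n-1}\cdot M'$.

Let $\overline E\subset\overline Y$ be the closure of $E$. Pushing forward sections gives
$$
\operatorname{vol}_{\overline Y}(L+\varepsilon H+t\overline E)\le\operatorname{vol}_V(L_\varepsilon+tE_V)
$$
for all real $t$. Equality holds at $t=0$, because every step of the MMP is $(L+\varepsilon H)$-negative. Both sides are differentiable at $t=0$, so their derivatives there agree. By (6.2),
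$$
\frac{d}{dt}\Big|_{t=0}\operatorname{vol}_{\overline Y}(L+\varepsilon H+t\overline E)\ge n(\lambda/m)^dh>0.
$$

This bound is independent of $\varepsilon$. Since $L$ is big and the volume is $C^1$, it also holds for $\varepsilon=0$. Hence $\operatorname{vol}(L+\overline E)>\operatorname{vol}(L)$.

So for some $k$, there is a section of $k(L+\overline E)$ that is not a section of $kL$. Over $X$ the divisor $H_0$ is zero and $E$ is exceptional. This section therefore restricts to a section of $\mathcal O_X(k(K_X+S))$ with negative logarithmic order along $E$. That contradicts (1a) and completes the proof of Theorem C. ∎

## References

- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).
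- [CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019); arXiv:1508.02456.
- [D] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [EV] H. Esnault, E. Viehweg, *Lectures on Vanishing Theorems*, Birkhäuser, 1992.
- [F] H. Flenner, *Extendability of differential forms on non-isolated singularities*, Invent. Math. 94 (1988).
- [G1] P. Graf, *Bogomolov–Sommese vanishing on log canonical pairs*, arXiv:1210.0421.
- [G2] P. Graf, *A note on Flenner's extension theorem*, arXiv:1905.01983.
- [GKK] D. Greb, S. Kebekus, S. Kovács, *Extension theorems for differential forms and Bogomolov–Sommese vanishing on log canonical varieties*, Compos. Math. 146 (2010).
- [GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
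- [KS] S. Kebekus, C. Schnell, *Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities*, J. Amer. Math. Soc. 34 (2021).
- [P] S. G. Park, *Du Bois complex and extension of forms beyond rational singularities*, arXiv:2311.15159.
- [SvS] J. Steenbrink, D. van Straten, *Extendability of holomorphic differential forms near isolated hypersurface singularities*, Abh. Math. Sem. Univ. Hamburg 55 (1985).
- [T] B. Tighe, *The holomorphic extension property for k-Du Bois singularities*, preprint, 2023.
- [XZG] C. Xu, Z. Zhuang, H. Guenancia, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, arXiv:2606.02401.
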